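\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\br}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[Singularities of the Euler equations are driven by compression]{Singularities of the compressible Euler equations\\ are driven by compression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compressible Euler equations; Shock formation; Continuation criterion; One-sided Lipschitz condition}
\subjclass[2020]{35Q31, 35L67, 35B44}

\begin{document}

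\begin{abstract}
We study the breakdown of smooth solutions of the compressible Euler equations, with no assumption of smallness, symmetry or irrotationality. Let $K(t)$ be the supremum of the negative part of the strain tensor. We prove that a 2D isentropic solution which stays away from vacuum can break down at time $T$ only if $\int_0^TK\,dt=\infty$. The same holds with variable entropy if the velocity is bounded. In two and three dimensions, a bounded solution with uniformly continuous density, away from vacuum, can break down only if $\limsup_{t\to T}(T-t)K(t)>0$. Point shocks show that this rate is optimal. Nothing is assumed about the positive part of the strain, the pressure gradient or the vorticity. The proof shows that expansion acts as a degenerate viscosity on Lagrangian time derivatives.
\end{abstract}

\maketitle

\section{Introduction}
An inviscid ideal gas in $\R^d$, $d\in\{2,3\}$, is described by
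\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla p=0\\
&\partial_ts+u\cdot\nabla s=0\\
&p=\tfrac1\gamma e^s\rho^\gamma .
\end{aligned}\right.
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $s$ the entropy, and $\gamma>1$. The case $s\equiv0$ is the isentropic system.

Let $S=\frac12(\nabla u+\nabla u^T)$ be the strain tensor. We define the \emph{compression rate}
\begin{equation}\label{defK}
K(t)=\inf\{\kappa\ge0:\ S(t,x)\ge-\kappa I\text{ for all }x\in\R^d\}.
\end{equation}
It is the largest relative rate at which a material line element shortens at time $t$. It vanishes for a plane rarefaction wave, however steep.

\begin{theorem}[Rough statement of the main theorem]
\textit{Away from vacuum, every singularity of the 2D isentropic Euler equations has $\int_0^TK\,dt=\infty$. In two and three dimensions, every singularity with bounded amplitude and continuous density compresses at the rate $(T-t)^{-1}$ of a shock, or faster, along a sequence of times.}
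\end{theorem}

In one dimension, the Riccati equations of Lax \cite{Lax} show that gradient blow-up comes from compression; see Chen--Pan--Zhu \cite{CPZ} for large data. In several dimensions, Sideris \cite{Sid} proved that breakdown occurs, and Christodoulou \cite{Chr} described it for irrotational flows. Shocks with vorticity were constructed by Luk--Speck \cite{LS}, Buckmaster--Shkoller--Vicol \cite{BSV1,BSV2} and Su \cite{Su}. The last paper, which is our starting point, produces 2D point shocks with a self-similar Burgers profile and a uniform $C^{1/3}$ bound. The geometry beyond the first singularity is studied in \cite{AS,SV,ASY}. Klainerman--Wang--Yang--Yu \cite{KWYY} recently showed that small, compactly supported, irrotational 3D data must form shocks. Implosions were found by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, and with vorticity blow-up by Chen--Cialdea--Shkoller--Vicol \cite{CCSV}.

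Each detailed description in this list concerns solutions close to a constant state or to a known model, and each is a description of compression. One would like to know whether this reflects the equations or only the choice of data. The general results available for arbitrary solutions are two-sided. By Majda \cite{Maj}, either the solution leaves every compact set of states or $\int_0^T\|\nabla(\rho,u,s)\|_{L^\infty}dt=\infty$. Chemin \cite{Che} replaced $\nabla u$ by its divergence and curl, following Beale--Kato--Majda \cite{BKM}. These criteria cannot distinguish a shock from a rarefaction. For incompressible flow, Ponce \cite{Pon} showed that the strain controls breakdown, but there $S$ is traceless and a lower bound on it is automatically two-sided.

The one-sided quantity $K$ is familiar from the relative entropy method \cite{Daf}. It governs $L^2$ stability, and hence the uniqueness of rarefaction waves \cite{CC,FK}. Applied to spatial translates, that argument bounds the $H^1$ norm, which is a full derivative or more short of classical well-posedness. We show that $K$ also controls all higher derivatives. To our knowledge this is the first one-sided continuation criterion for \eqref{euler} in more than one dimension.

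The proof has three steps; Appendix \ref{toy} gives a toy model.
\begin{enumerate}
\item We differentiate in time in Lagrangian coordinates, a device used in elastodynamics and for free boundaries \cite{DH,CLS}. The pressure gradient, which has no sign, then disappears from the cubic terms. The one remaining cubic term is, modulo a null Lagrangian, coercive with a good sign wherever the gas expands.
\item The remaining error is the space-time $L^5$ norm of $(\nabla u,\nabla p)$. A space-time elliptic estimate reduces it to the positive part of $\dv u$.
\item This error scales exactly like the good term. We absorb it using the small oscillation of a continuous density. In two dimensions we use instead a critical norm made finite by the $H^1$ estimate, much as in Ladyzhenskaya's argument for the Navier--Stokes equations.
\end{enumerate}

We leave three questions open. We do not exclude the formation of vacuum. We need continuity of the density when $d=3$. Finally, we do not know whether the lower bound on $S$ can be weakened to a lower bound on $\dv u$.

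\section{Preliminaries}
Throughout, the data satisfy $(\rho_0-1,u_0,s_0)\in H^\infty(\R^d)$ and $\inf\rho_0>0$, and $[0,T)$ is the maximal interval of existence in this class. We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, and $|\cdot|$ for the Euclidean norm of a vector or matrix. An integral without a domain is taken over $\R^d$.

\subsection{Material derivatives}
Let $D_t=\partial_t+u\cdot\nabla$, so that $\frac d{dt}\int\rho g=\int\rho D_tg$. With the convention $(\nabla Z)_{ij}=\partial_jZ_i$, set
\begin{gather*}
V=D_tu=-\nabla p/\rho,\qquad Y=D_t^2u,\qquad A_j=\nabla D_t^{j-1}u,\qquad G=A_1,\qquad A=A_2,\\
\theta=\tr G,\qquad\omega=G-G^T,\qquad\pi=\gamma p\theta=-D_tp,\qquad f=|G|+|V|.
\end{gather*}
Write $a\wedge b=a\otimes b-b\otimes a$. From \eqref{euler} and $D_t\nabla g=\nabla D_tg-G^T\nabla g$ we obtain
\begin{gather}
D_tG=A-G^2,\qquad A_3=D_tA+AG,\qquad D_t\nabla s=-G^T\nabla s,\label{idG}\\
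\rho Y=\nabla\pi+\rho(\theta V-G^TV),\qquad D_t\pi=\gamma p\,(\tr A-\tr G^2-\gamma\theta^2),\label{idY}\\
A-A^T=\gamma^{-1}V\wedge\nabla s.\label{idcurl}
\end{gather}
Let $P\ge0$ be the positive part of the symmetric matrix $S$. Then
\begin{equation}\label{P}
|P|\le|G|,\qquad|G-P|\le C(K+|\omega|),\qquad|G|\le\theta+C(K+|\omega|).
\end{equation}

\subsection{Lagrangian coordinates}
Let $X(t,a)$ be the flow of $u$ and $F=\nabla_aX$. The momentum equation is
\begin{equation}\label{lag}
\rho_0\partial_t^2X=\dv_aW'(F),\qquad W(F)=\frac{p_0(a)}{\gamma-1}(\det F)^{1-\gamma},\qquad W'(F)=-p\cof F.
\end{equation}
Denote by $w_l$ the $l$-th derivative at $B=0$ of $B\mapsto\frac1{\gamma-1}\det(I+B)^{1-\gamma}$. It is a symmetric $l$-linear form with constant coefficients. Since $\partial_t^jF=A_jF$, we may define
\begin{equation}\label{bracket}
\br{j_1\cdots j_l}:=\int D^lW(F)[\partial_t^{j_1}F,\dots,\partial_t^{j_l}F]\,da=\int p\,w_l[A_{j_1},\dots,A_{j_l}]\,dx.
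\end{equation}
The first expression shows how to differentiate a bracket in time: add an index $1$, or raise one index by $1$, and sum over these choices. The second shows that its size does not involve $F$.

\begin{lemma}\label{identities}
Set
\begin{align*}
\mathcal E_2&=\int\rho|D_t^2u|^2+\br{22}+2\br{112},\\
\mathcal E_3&=\int\rho|D_t^3u|^2+\br{33}+6\br{123}+2\br{1113}-2\br{222}.
\end{align*}
Then
\begin{align}
\mathcal E_2'&=5\br{122}+2\br{1112},\label{E2}\\
\mathcal E_3'&=7\br{133}+12\br{1123}+2\br{11113}-2\br{1222}.\label{E3}
\end{align}
\end{lemma}
\begin{proof}
Differentiate \eqref{lag} $j$ times in $t$ and test with $\partial_t^{j+1}X$, for $j=2,3$. This gives
\[
\frac d{dt}\int\rho|D_t^2u|^2=-2\br{23}-2\br{113},\qquad\frac d{dt}\int\rho|D_t^3u|^2=-2\br{34}-6\br{124}-2\br{1114}.
\]
The result follows from
\begin{align*}
\br{22}'&=2\br{23}+\br{122},&\br{112}'&=\br{113}+2\br{122}+\br{1112},\\
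\br{33}'&=2\br{34}+\br{133},&\br{123}'&=\br{124}+\br{223}+\br{133}+\br{1123},\\
\br{222}'&=3\br{223}+\br{1222},&\br{1113}'&=\br{1114}+3\br{1123}+\br{11113}.\qedhere
\end{align*}
\end{proof}

\subsection{The sign of the cubic form}
The next lemma is the source of the dissipation. Put $\eta=\frac12\min(1,\gamma-1)$.

\begin{lemma}\label{sign}
Let $Z\in H^\infty$ be a vector field and $M=\nabla Z$. Then, with $C=C(d,\gamma)$,
\begin{equation}\label{w2}
\Big|\int p\,w_2[M,M]-\gamma\int p\,(\dv Z)^2\Big|\le C\int|\nabla p||Z||M|,
\end{equation}
\begin{equation}\label{w3}
\begin{aligned}
\int p\,w_3[G,M,M]\le{}&-\gamma\eta\int p\,|G||M|^2+C\int p\,(K+|\omega|)|M|^2\\
&+C\int|G||M|\big(p\,|M-M^T|+|\nabla p||Z|\big).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Expanding $\log\det(I+B)=\tr B-\frac12\tr B^2+\frac13\tr B^3-\cdots$ gives
\begin{align*}
w_2[M,M]&=\gamma(\tr M)^2-\big((\tr M)^2-\tr M^2\big),\\
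w_3[B,M,M]&=-(\gamma-1)^2\tr B(\tr M)^2-(\gamma-1)\big(\tr B\tr M^2+2\tr M\tr BM\big)-2\tr BM^2 .
\end{align*}
Since $(\tr M)^2-\tr M^2=\dv(Z\dv Z-MZ)$, we obtain \eqref{w2}.

Next, let
\[
n(B,M)=D^3{\det}(I)[B,M,M]=\tr B\big((\tr M)^2-\tr M^2\big)-2\tr M\tr BM+2\tr BM^2 .
\]
Then $w_3[B,M,M]=-\gamma Q(B,M)+(\gamma-1-\gamma\eta)\,n(B,M)$, where
\[
Q(B,M)=(\gamma-1)\tr B(\tr M)^2+2\tr BM^2-\eta\,n(B,M).
\]
If $d=2$, then $n=0$. If $d=3$, then
\[
n(G,M)=\partial_b\big(\epsilon_{ijl}\epsilon_{abc}\,\partial_au_i\,Z_j\,\partial_cZ_l\big).
\]
In both cases $|\int p\,n(G,M)|\le C\int|\nabla p||G||Z||M|$.

It remains to bound $Q$ from below. Suppose first that $M$ is symmetric and $B=e\otimes e$ with $|e|=1$. Let $M'$ be the block of $M$ on $e^\perp$. Then $n(B,M)=(\tr M')^2-|M'|^2$. Also
\[
(\tr M')^2\le2(\tr M)^2+2|Me|^2,\qquad|M|^2\le2|Me|^2+|M'|^2 .
\]
Hence
\[
Q(B,M)\ge(\gamma-1-2\eta)(\tr M)^2+(2-2\eta)|Me|^2+\eta|M'|^2\ge\eta|M|^2 .
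\]
By linearity in $B$, we get $Q(P,M)\ge\eta\tr P\,|M|^2\ge\eta|P||M|^2$ for symmetric $M$. Passing to a general $M$ costs $C|G||M||M-M^T|$. Replacing $P$ by $G$ costs $C(K+|\omega|)|M|^2$, by \eqref{P}. This proves \eqref{w3}.
\end{proof}

\subsection{The classical criterion}
We use the following standard fact \cite{Maj,Che}.

\begin{lemma}\label{classical}
If $T<\infty$ and $\rho$ is bounded above and away from zero, then
\[
\int_0^T\big(\|\theta\|_\infty+\|\omega\|_\infty+\|V\|_\infty+\|\nabla s\|_\infty\big)dt=\infty .
\]
\end{lemma}

Indeed, if the integral is finite, then $u$ is bounded in $L^2\cap L^\infty$. A symmetrized $H^3$ norm $y\ge e$ of the solution obeys $y'\le C(\|f\|_\infty+\|\nabla s\|_\infty)y$, and $\|G\|_\infty\le C(1+\|\theta\|_\infty+\|\omega\|_\infty)\log y$. So $y$ stays bounded and the solution continues.

\section{Main result}
\subsection{Statements}
\begin{theorem}[Two dimensions]\label{main2}
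\textit{Let $d=2$ and $T<\infty$, and suppose that $\inf_{[0,T)\times\R^2}\rho>0$. If the flow is isentropic, or if $u$ is bounded, then}
\[
\int_0^TK(t)\,dt=\infty .
\]
\end{theorem}

\begin{theorem}[Rate of compression in two and three dimensions]\label{main3}
\textit{Let $d\in\{2,3\}$ and $T<\infty$. Suppose that, on $[0,T)\times\R^d$, the density is uniformly continuous and}
\begin{equation}\label{L}
L^{-1}\le\rho\le L,\qquad|u|+|s|\le L .
\end{equation}
\textit{Then there is $N=N(d,\gamma,L)$ such that}
\[
\int_0^T\exp\Big(N\int_0^tK\Big)dt=\infty .
\]
\textit{In particular $\int_0^TK\,dt=\infty$ and $\limsup_{t\to T}(T-t)K(t)\ge1/N$.}
\end{theorem}

The point shocks of \cite{BSV2,Su} are bounded, uniformly H\"older continuous and away from vacuum, and they have $K\le C/(T-t)$. So the rate in Theorem \ref{main3} is optimal, and the integral in Theorem \ref{main2} can diverge only logarithmically.

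A bound on $K$ does not by itself bound the gradient: a centered rarefaction wave has $K=0$ and $\|\nabla u\|_\infty\sim1/t$. The theorems say that such waves cannot be produced from smooth data without compression.

One consequence is that the one-sided condition which gives uniqueness of weak solutions also gives their regularity.

\begin{corollary}\label{weak}
\textit{Let $(\rho,u)$ be a bounded entropy solution of the 2D isentropic system on $[0,T_1]$, with smooth data as above and $\operatorname{ess\,inf}\rho>0$. Suppose that $\nabla u+\nabla u^T\ge-\kappa(t)I$ in distributions for some $\kappa\in L^1(0,T_1)$. Then the solution is smooth on $[0,T_1]$.}
\end{corollary}

\subsection{Assumptions and constants}
We argue by contradiction. Let $\Lambda(t)=\exp\int_0^tK$. In Sections \ref{sec:imm}--\ref{sec:third} we assume that $T<\infty$ and that one of the following holds.
\begin{itemize}
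\item[(A)] The hypotheses of Theorem \ref{main2} hold, and $\Lambda(T)<\infty$.
\item[(B)] The hypotheses of Theorem \ref{main3} hold, and $\int_0^T\Lambda^Ndt<\infty$.
\end{itemize}
Since $D_t\log\rho=-\theta\le dK$, the density is bounded in case (A) too. Thus in both cases $\rho$ and $p$ lie between positive constants.

We use three kinds of constants, none of which depends on $t$ except as shown.
\begin{itemize}
\item $C$ and $c$ are positive. They depend only on $d,\gamma,L$ in case (B), and may depend on the solution in case (A).
\item $C_0$ may depend on the solution in both cases.
\item $m=m(t)$ denotes any function of the form $C_0\Lambda(t)^C$.
\end{itemize}
Only finitely many functions $m$ occur, and their exponents do not depend on $N$. We fix $N$ larger than all these exponents. Then every $m$ is nondecreasing and integrable on $[0,T)$. Writing $k=K+m$, we therefore have
\begin{equation}\label{expk}
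\exp\Big(C\int_0^tk\Big)\le m(t).
\end{equation}

\section{Immediate consequences of the assumptions}\label{sec:imm}
\subsection{Entropy and vorticity}
\begin{lemma}\label{vort}
We have $\|\nabla s\|_{L^2\cap L^\infty}+\|\omega\|_{L^2\cap L^\infty}\le m$.
\end{lemma}
\begin{proof}
Work along the trajectory with label $a$. By \eqref{idG}, $D_t|\nabla s|^2\le2K|\nabla s|^2$, so $|\nabla s|\le\Lambda|\nabla s_0(a)|$. By \eqref{idG} and \eqref{idcurl}, the matrix $\tilde\omega=\omega-\gamma^{-1}u\wedge\nabla s$ satisfies
\[
D_t\tilde\omega+\tilde\omega G+G^T\tilde\omega=-\gamma^{-1}(G^Tu)\wedge\nabla s .
\]
Either $\nabla s=0$ or $u$ is bounded. Hence $D_t|\tilde\omega|\le2K|\tilde\omega|+C|G||\nabla s|$. Moreover $\int_0^t\theta=\log(\rho_0/\rho)\le C$, so \eqref{P} gives
\[
\int_0^t|G|\le C\Big(1+\log\Lambda+\int_0^t|\omega|\Big).
\]
With $g=|\omega_0|+|\nabla s_0|\in L^2\cap L^\infty$, it follows that
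\[
|\omega|\le C\Lambda^4g(a)\Big(1+\int_0^t|\omega|\Big).
\]
Since $\Lambda^4$ is integrable, Gronwall's inequality gives $|\omega|\le m\,g(a)$. The $L^2$ bounds follow because $\rho\,dx=\rho_0\,da$.
\end{proof}

In particular, $K+|\omega|\le k$ from now on.

\subsection{First derivatives}
\begin{lemma}\label{H1}
We have $\|f\|_2\le m$ and $\|(u,\rho-1,s)\|_2\le C_0$. In case (A), moreover, $\int_0^T\!\int|G|^3<\infty$.
\end{lemma}
\begin{proof}
Let $E_1=\int\big(\rho|G|^2+|\nabla p|^2/(\gamma p)\big)$. We use \eqref{idG}, $D_t\nabla p=-\nabla\pi-G^T\nabla p$ and $\nabla\rho/\rho=(\nabla p/p-\nabla s)/\gamma$. The terms with second derivatives cancel after integration by parts, leaving
\[
E_1'=-\int\Big(2\rho\tr(G^TSG)+(\gamma-1)\theta\frac{|\nabla p|^2}{\gamma p}+\frac2\gamma\nabla p\cdot G\nabla s\Big).
\]
By \eqref{P}, $\tr(G^TSG)=\tr P^3+O(k|G|^2)\ge c|G|^3-Ck|G|^2$. Also $\theta\ge-dK$. Therefore
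\[
E_1'+c\int|G|^3\le CkE_1 ,
\]
and \eqref{expk} gives the claims on $f$ and $G$. The remaining bounds follow by integrating $D_tu=V$, $D_t\log\rho=-\theta$ and $D_ts=0$ in $L^2(\rho\,dx)$.
\end{proof}

\subsection{The flow map}
In case (A), the flow is uniformly bi-Lipschitz:
\begin{equation}\label{bilip}
|F|+|F^{-1}|\le C .
\end{equation}
Indeed, $\partial_t|F\xi|^2=2F\xi\cdot SF\xi\ge-2K|F\xi|^2$ bounds all singular values of $F$ from below. Their product $\rho_0/\rho$ is bounded above.

\section{Energy estimate of second order}
Set $e_2=\|Y\|_2^2+\|A\|_2^2+\|f\|_4^4$, and
\[
\mathcal M(t)=\sup_{[0,t]}e_2+\int_0^t\!\!\int|G||A|^2,\qquad\mathcal I(t)=\int_0^t\!\!\int f^5 .
\]

\begin{proposition}\label{second}
For all $t<T$,
\begin{equation}\label{Mineq}
\mathcal M(t)\le m(t)+C\int_0^tk\mathcal M+C\,\mathcal I(t).
\end{equation}
\end{proposition}
\begin{proof}
Apply \eqref{w3} with $Z=V$ and $M=A$. We have $|\nabla p|\le C|V|$, and $|A-A^T|\le m|V|$ by \eqref{idcurl}. Hence \eqref{E2} gives
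\begin{equation}\label{E2ineq}
\mathcal E_2'+c\int|G||A|^2\le Ck\,e_2+C\int|G|f^2|A| .
\end{equation}

We add the quartic functional $\mathcal Q=\int\rho(|G|^4+|V|^4)$. By \eqref{idY} and an integration by parts,
\[
\frac d{dt}\int\rho|V|^4=4\int|V|^2V\cdot\rho Y=-4\int\pi\dv(|V|^2V)+O\Big(\int f^5\Big).
\]
Together with $D_tG=A-G^2$, this gives
\begin{equation}\label{Qineq}
\mathcal Q'\le C\int\big(|G|f^2|A|+f^5\big).
\end{equation}

By \eqref{w2},
\[
\Big|\mathcal E_2-\int\big(\rho|Y|^2+\gamma p(\tr A)^2\big)\Big|\le C\|f\|_4^2\|A\|_2 .
\]
Also $\|A\|_2^2=\|\tr A\|_2^2+\frac12\|A-A^T\|_2^2\le\|\tr A\|_2^2+m$, by Lemma \ref{H1}. So for a large constant $C_1$ we have $e_2\le C(\mathcal E_2+C_1\mathcal Q)+m$.

Now add $C_1$ times \eqref{Qineq} to \eqref{E2ineq}. By Young's inequality, $|G|f^2|A|\le\delta|G||A|^2+C_\delta f^5$, and for small $\delta$ the first term is absorbed on the left. Integrating in time proves \eqref{Mineq}.
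\end{proof}

\section{Estimates for the error term}
\subsection{The pressure gradient}
The dissipation in $\mathcal M$ carries the weight $|G|$, so it does not see the pressure gradient directly. The next lemma removes $V$ from $\mathcal I$.

\begin{lemma}\label{pressure}
For all $t<T$,
\[
\mathcal I(t)\le m(t)+C\int_0^t\!\!\int\theta_+^5+C\int_0^tk\mathcal M .
\]
\end{lemma}
\begin{proof}
By \eqref{P}, at each point either $|G|\le2\theta_+$ or $|G|\le Ck$. So $|G|^5\le32\,\theta_+^5+Ck|G|^4$. It therefore suffices to prove
\begin{equation}\label{VG}
\|V\|\le C\|G\|+m(t)\qquad\text{for }t\ge T/2,
\end{equation}
where $\|\cdot\|$ is the norm of $L^5((0,t)\times\R^d)$. We use Lemma \ref{mixed} in each case.

\emph{Case} (A). In Lagrangian coordinates, take
\[
v=\rho_0\partial_tX,\qquad\Pi=(p-\gamma^{-1})\cof F,\qquad R=0 .
\]
Then $\partial_tv+\dv_a\Pi=0$, by \eqref{lag} and $\dv_a\cof F=0$. By \eqref{bilip},
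\[
|\partial_t\Pi|\le C|G|,\qquad|\nabla_av|\le C(|G|+|u|).
\]
By Lemma \ref{H1}, $u$ and $p-\gamma^{-1}$ are bounded in $H^1(\R^2)\subset L^5$. Since $\partial_tv=\rho_0V$, Lemma \ref{mixed} with $\varepsilon=1$ gives \eqref{VG}.

\emph{Case} (B). Let $h=\gamma p/((\gamma-1)\rho)$ be the enthalpy. Then $V=-\nabla h+\gamma^{-1}h\nabla s$ and $D_th=-(\gamma-1)h\theta$. In Eulerian coordinates, take
\[
v=u,\qquad\Pi=\big(h-\tfrac1{\gamma-1}\big)I,\qquad R=\gamma^{-1}h\nabla s-Gu .
\]
Since $u$ is bounded, $|\partial_t\Pi|\le C(f+|\nabla s|)$ and $|R|\le C(|G|+|\nabla s|)$. Both $v$ and $\Pi$ are bounded in $L^2\cap L^\infty$. As $V=\partial_tu+Gu$, Lemma \ref{mixed} gives
\[
\|V\|\le C\varepsilon\|V\|+C\varepsilon^{-1}\|G\|+m(t).
\]
Choosing $\varepsilon$ small proves \eqref{VG}.
\end{proof}

\subsection{The expanding part}
\begin{lemma}\label{absorb}
For each $\delta>0$ there is $C_0(\delta)$ such that, for all $t<T$,
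\[
\int_0^t\!\!\int\theta_+^5\le C_0(\delta)+\delta\big(\mathcal M(t)+\mathcal I(t)\big).
\]
\end{lemma}
\begin{proof}
The solution is smooth on compact subintervals of $[0,T)$. So it suffices to estimate the integral over $(t_0,t)$, where $t_0=t_0(\delta)$ is close to $T$ and $t\ge(t_0+T)/2$.

\emph{Case} (B). Define $\varphi$ by $D_t\varphi=-\theta$ and $\varphi(t_0)=0$. This is the increment of $\log\rho$ along a trajectory. Since $u$ is bounded and $\log\rho$ is uniformly continuous, $\mu:=\sup_{t\ge t_0}\|\varphi\|_\infty$ tends to $0$ as $t_0\to T$. We have
\[
\frac d{dt}\int\rho\varphi\,\theta_+^4=-\int\rho\,\theta_+^5+4\int\rho\varphi\,\theta_+^3D_t\theta,\qquad|D_t\theta|\le C(|A|+|G|^2).
\]
Integrating and using $|G|^3|A|\le|G||A|^2+f^5$, we get
\[
\int_{t_0}^t\!\int\theta_+^5\le C\mu\big(\mathcal M(t)+\mathcal I(t)\big).
\]
It remains to choose $t_0$ with $C\mu\le\delta$.

\emph{Case} (A). Let $\beta=\pi_+$, which is comparable to $\theta_+$. We first claim that
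\begin{equation}\label{beta}
\int_0^t\!\!\int\beta\big(|D_t\beta|^2+|\nabla\beta|^2\big)\le C\big(\mathcal M(t)+\mathcal I(t)\big).
\end{equation}
The first term is controlled because $|D_t\beta|\le C(|A|+|G|^2)$, by \eqref{idY}. For the second, we compute $\int\nabla(\beta^2)\cdot Y$ in two ways. By \eqref{idY}, it equals
\[
2\int\frac\beta\rho|\nabla\beta|^2+O\Big(\int\beta|\nabla\beta|f^2\Big).
\]
By \eqref{idG} we have $\dv Y=D_t\tr A+\tr AG$, so it also equals
\[
-\frac d{dt}\int\beta^2\tr A+O\Big(\int\beta|D_t\beta||A|+|G|^3|A|\Big).
\]
Since $\int\beta^2|A|\le Ce_2$, integration in time and Young's inequality give \eqref{beta}.

Now apply \eqref{GN} to $\phi=\beta^{3/2}$ in Lagrangian coordinates on $(t_0,t)\times\R^2$. By \eqref{bilip} and \eqref{beta},
\[
\int_{t_0}^t\!\int\beta^5\le C\Big(\int_{t_0}^T\!\!\int|G|^3\Big)^{2/3}\big(\mathcal M(t)+\mathcal I(t)\big)+C_0(t_0).
\]
By Lemma \ref{H1}, the factor in front tends to $0$ as $t_0\to T$.
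\end{proof}

\subsection{Closure of the second order estimate}
\begin{proposition}\label{H2}
We have $e_2\le m$.
\end{proposition}
\begin{proof}
Proposition \ref{second} and Lemma \ref{pressure} give
\[
\mathcal M(t)+\mathcal I(t)\le m(t)+C\int_0^tk\mathcal M+C\int_0^t\!\!\int\theta_+^5 .
\]
Apply Lemma \ref{absorb} with $C\delta\le\frac12$. All terms are finite for $t<T$, so we can absorb the last one. This leaves $\mathcal M(t)\le m(t)+C\int_0^tk\mathcal M$. Gronwall's inequality and \eqref{expk} conclude the proof.
\end{proof}

\section{Energy estimate of third order}\label{sec:third}
At this order the error terms are subcritical, and only the sign in \eqref{w3} is needed. Set
\[
e_3=1+\|D_t^3u\|_2^2+\|A_3\|_2^2,\qquad z=1+\|A\|_6+\|Y\|_6+\|\nabla\theta\|_6 .
\]

\subsection{Elliptic estimates}
\begin{lemma}\label{elliptic}
We have $\|f\|_6\le m$, $\|f\|_{12}\le mz^{1/4}$ and $z\le m\,e_3^{1/2}$. Moreover,
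\begin{equation}\label{products}
\|f(|A|+|Y|)\|_2+\|A_3-A_3^T\|_2\le mz^{1/2},\qquad\|A_3-A_3^T\|_3\le mz .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{idY}, $|\nabla\theta|\le C(|Y|+f^2)$. So Lemma \ref{H1} and Proposition \ref{H2} give $\|\theta\|_{H^1}+\|V\|_{H^1}\le m$. We use the div-curl estimate $\|G\|_r\le C_r(\|\theta\|_r+\|\omega\|_r)$, Lemma \ref{vort}, and the inequalities
\[
\|g\|_6\le C\|g\|_{H^1},\qquad\|g\|_{12}\le C\|g\|_6^{3/4}\|g\|_{W^{1,6}}^{1/4}\qquad(d\le3).
\]
These give the two bounds on $f$.

Interpolating between $L^2$ and $L^6$, we have $\|A\|_3+\|Y\|_3\le mz^{1/2}$. By \eqref{idG} and \eqref{idcurl},
\[
|A_3-A_3^T|\le C|G||A|+m(|Y|+f^2).
\]
H\"older's inequality now gives \eqref{products}.

It remains to bound $z$. Applying $D_t$ to the first identity in \eqref{idY} gives
\[
\nabla D_t\pi=\rho D_t^3u+O\big(f(|A|+|Y|)+f^3\big).
\]
The second identity gives $\|D_t\pi\|_2\le m$. Hence $\|D_t\pi\|_6\le m(e_3^{1/2}+z^{1/2})$. Using that identity again, together with \eqref{idcurl} and the div-curl estimate for $V$, we find
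\[
\|A\|_6\le C\|D_t\pi\|_6+C\|f\|_{12}^2+m\le m(e_3^{1/2}+z^{1/2}).
\]
Finally, $\|Y\|_6\le m\,e_3^{1/2}$ and $\|\nabla\theta\|_6\le C\|Y\|_6+mz^{1/2}$. Thus $z\le m(e_3^{1/2}+z^{1/2})$, which implies $z\le m\,e_3^{1/2}$.
\end{proof}

\subsection{Closure of the third order estimate}
\begin{proposition}\label{H3}
We have $e_3\le m$.
\end{proposition}
\begin{proof}
We first compare $\mathcal E_3$ with $e_3$. By \eqref{w2} with $Z=Y$, and Lemma \ref{elliptic},
\begin{align*}
\Big|\mathcal E_3-\int\big(\rho|D_t^3u|^2+\gamma p(\tr A_3)^2\big)\Big|&\le C\int\Big(\big(f|Y|+f|A|+f^3\big)|A_3|+|A|^3\Big)\\
&\le m\big(z^{1/2}e_3^{1/2}+z^{3/2}\big)\le m\,e_3^{3/4}.
\end{align*}
Also $\|A_3\|_2^2\le\|\tr A_3\|_2^2+mz$. Young's inequality gives
\begin{equation}\label{coercive}
e_3\le C\mathcal E_3+m .
\end{equation}

We now estimate the terms of \eqref{E3}. Apply \eqref{w3} with $Z=Y$ and discard the negative term:
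\[
\br{133}\le Ck\,e_3+C\|G\|_6\|A_3\|_2\big(\|A_3-A_3^T\|_3+\|V\|_6\|Y\|_6\big)\le Ck\,e_3+m\,e_3 .
\]
For the other terms, H\"older's inequality and Lemma \ref{elliptic} give
\begin{align*}
|\br{1123}|&\le C\|G\|_6^2\|A\|_6\|A_3\|_2\le m\,e_3,\\
|\br{11113}|&\le C\|G\|_6^2\|G\|_{12}^2\|A_3\|_2\le m\,e_3,\\
|\br{1222}|&\le C\|G\|_6\|A\|_2\|A\|_6^2\le m\,e_3 .
\end{align*}
Hence $\mathcal E_3'\le Ck\,e_3$. By \eqref{coercive},
\[
e_3(t)\le m(t)+C\int_0^tk\,e_3 .
\]
Gronwall's inequality and \eqref{expk} conclude the proof.
\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
If Theorem \ref{main2} fails, then (A) holds. If the first conclusion of Theorem \ref{main3} fails, then (B) holds. In either case, Lemma \ref{elliptic} and Proposition \ref{H3} give $\|\theta\|_{W^{1,6}}+\|V\|_{W^{1,6}}\le m$. Since $W^{1,6}\subset L^\infty$, Lemma \ref{vort} yields
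\[
\|\theta\|_\infty+\|\omega\|_\infty+\|V\|_\infty+\|\nabla s\|_\infty\le m .
\]
The right side is integrable on $[0,T)$, which contradicts Lemma \ref{classical}.

For the last statement of Theorem \ref{main3}, suppose that $K(t)\le b/(T-t)$ near $T$ with $b<1/N$. Then $\Lambda^N\le C_0(T-t)^{-bN}$ is integrable, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
By weak-strong uniqueness \cite[Chapter 5]{Daf}, a bounded entropy solution coincides with the classical solution with the same data as long as the latter exists. Suppose $T\le T_1$. Then the classical solution stays away from vacuum on $[0,T)$ and has $2K\le|\kappa|$ almost everywhere. This contradicts Theorem \ref{main2}, so $T>T_1$.
\end{proof}

\appendix
\section{Toy model of the 1D Burgers equation}\label{toy}
For a smooth decaying solution of $u_t+uu_x=0$,
\[
\frac d{dt}\int u_x^2=-\int u_x^3,\qquad\frac d{dt}\int u_{xx}^2=-5\int u_xu_{xx}^2,\qquad\frac d{dt}\int u_{xxx}^2=-7\int u_xu_{xxx}^2 .
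\]
So a lower bound $u_x\ge-K(t)$ controls all three norms, and the positive part of $u_x$ is dissipative. The coefficients $5$ and $7$ reappear in \eqref{E2} and \eqref{E3}. In the last identity, the term $u_{xx}^2u_{xxx}$ drops out because it is an exact derivative. The term $\br{223}$ is removed in Lemma \ref{identities} for the same reason.

\section{Interpolation}
\begin{lemma}\label{mixed}
Let $\|\cdot\|$ be the norm of $L^5((0,t)\times\R^d)$. Suppose that smooth fields $v$, $R$ and a smooth matrix field $\Pi$ satisfy $\partial_tv+\dv\Pi=R$, and that the norms below are finite. Then, for $0<\varepsilon\le1$ and with $C=C(d)$,
\[
\|\partial_tv\|\le C\big(\varepsilon\|\partial_t\Pi\|+\varepsilon^{-1}\|\nabla v\|+\|R\|+t^{-1}\|v\|+t^{-1}\|\Pi\|\big).
\]
\end{lemma}
\begin{proof}
For $-t/2<\tau<0$, set
\[
v(\tau)=3v(-\tau)-2v(-2\tau),\qquad(\Pi,R)(\tau)=-3(\Pi,R)(-\tau)+4(\Pi,R)(-2\tau).
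\]
Extend across $\tau=t$ in the same way. The extensions are continuous and satisfy the same equation. Take a cutoff $\chi(\tau)$ supported in $(-t/2,3t/2)$, equal to $1$ on $[0,t]$, with $|\chi'|\le C/t$. Put $\bar v=\chi v$, $\bar\Pi=\chi\Pi$ and $\bar R=\chi R+\chi'v$. On $\R^{1+d}$ we have
\[
(\partial_\tau^2+\varepsilon^{-2}\Delta)\bar v=\partial_\tau\bar R+\varepsilon^{-1}\dv\big(\varepsilon^{-1}\nabla\bar v-\varepsilon\,\partial_\tau\bar\Pi\big).
\]
The claim follows from the $L^5$ boundedness of the Riesz transforms in the variables $(\tau,\varepsilon x)$.
\end{proof}

We also use the Gagliardo--Nirenberg inequality on a slab $\Sigma=(t_0,t)\times\R^2$:
\begin{equation}\label{GN}
\|\phi\|_{L^{10/3}(\Sigma)}^{10/3}\le C\|\phi\|_{L^2(\Sigma)}^{4/3}\Big(\|\nabla_{t,a}\phi\|_{L^2(\Sigma)}^2+(t-t_0)^{-2}\|\phi\|_{L^2(\Sigma)}^2\Big).
\end{equation}
Here $C$ is absolute. It follows from the inequality on $\R^3$ by even reflection and a cutoff in time.

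\end{document}
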